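\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exmp}{Example}[subsection]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}
\title[On the Krylov--Safonov Estimates for Equations with Memory]{On the Krylov--Safonov Estimates for Diffusion Equations with Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Aleksandrov--Bakelman--Pucci--Krylov maximum principle, the weak Harnack inequality and interior H\"older estimates for the equation $\partial_t^fu=a^{ij}(t,x)\partial_{ij}u+g$. The coefficients are uniformly elliptic and merely measurable, and $\partial_t^f$ is the nonlocal derivative attached to an arbitrary subordinator, the Caputo derivative being the main example. The constants and the spatial H\"older exponent do not depend on the subordinator. The H\"older estimates hold in divergence form too. In both forms, all bounded solutions are continuous if and only if the potential measure of the subordinator is absolutely continuous. The proofs rest on the exit from open sets of a time-changed diffusion, observed conditionally on its clock.
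\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The subject of this paper is the regularity of solutions to diffusion equations with memory and rough coefficients. Let $\sigma$ be a subordinator with Laplace exponent $f$, and let $\partial_t^f$ be the associated nonlocal derivative, which for $f(\lambda)=\lambda^\alpha$ is the Caputo derivative of order $\alpha$. We consider
\begin{equation}\label{eq:intro}
\partial_t^fu=a^{ij}(t,x)\partial_{ij}u+g,
\end{equation}
where $a$ is uniformly elliptic and only measurable. Equations of this type govern diffusions time-changed by the inverse of $\sigma$ (e.g.\ \cite{Chen}), and they arise on linearizing fully nonlinear equations with a Caputo derivative, such as those in \cite{TY}. For the ordinary time derivative, three estimates hold with no smoothness of $a$: Krylov's maximum principle, the weak Harnack inequality and the H\"older estimate of Krylov and Safonov \cite{KS} (see \cite{Kry,Lie}). The regularity theory of fully nonlinear equations is built on them. The problem we address is whether they survive in the presence of memory.

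In divergence form, where energy methods apply, much is known. Zacher proved the H\"older estimate \cite{Z1} and the weak Harnack inequality \cite{Z2} for the Caputo derivative. Kubica, Ryszewska and Zacher extended them to distributed order derivatives \cite{KRZ1} and to a class of kernels subject to several structural conditions \cite{KRZ2}. The full Harnack inequality is false in dimension $d\ge2$, even for the Laplacian \cite{DKSZ}. In non-divergence form, the $L^p$ theory of Dong and Kim \cite{DK2} needs small mean oscillation of $a$ in the space variable, and the H\"older estimates of Allen \cite{Al} concern equations whose spatial operator is itself nonlocal. To our knowledge, none of the three estimates was available for \eqref{eq:intro}, even for the Caputo derivative. One obstacle is that the classical proof of the maximum principle recognizes $\partial_tu\det D^2u$ as a Jacobian, and this has no evident nonlocal counterpart.

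We prove all three estimates, for every subordinator (Theorems \ref{thm:abp}, \ref{thm:harnack}, \ref{thm:space} and \ref{thm:time}). In space, the H\"older exponent is that of the equation without memory. In time, the modulus of continuity is a power of the modulus of continuity, in total variation, of the potential measure of $\sigma$, and this is optimal up to the power. The H\"older estimates also hold in divergence form, where they require no condition at all on the kernel. As a consequence we characterize the kernels for which all bounded solutions are continuous (Corollary \ref{cor:iff}). We work with solutions having Sobolev derivatives in space; viscosity solutions are not treated.

The starting point is an idea of Ascione, Pirozzi and Toaldo \cite{APT}. If a Markov process $M$ leaves an open set at time $T$, then its time change by the inverse of $\sigma$ leaves the set at time $\sigma(T-)$. Conditioning on $T$, they split the study of this exit time into a question on $M$ and a question on $\sigma$. When the coefficients depend on $t$, the process $M$ is no longer independent of $\sigma$. However, the splitting can be recovered by conditioning on the path of $\sigma$. Given this path, $M$ is an ordinary diffusion whose coefficients are very irregular in time, and the classical estimates tolerate exactly this kind of irregularity. It then remains to average over the clock. The representation of solutions of non-autonomous fractional equations as averages over the paths of $\sigma$ is not new: see Kolokoltsov \cite{Kol}. Krylov and Priola \cite{KP} transferred estimates between parabolic equations by averaging over Poisson paths.

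Section \ref{sec:exit} contains the construction of the process, Section \ref{sec:est} the estimates, and Section \ref{sec:models} some examples and applications. The facts on ordinary diffusions that we need are derived from the classical theory in Appendix \ref{app}.

\section{The exit from open sets}\label{sec:exit}
In this section we represent solutions by means of a diffusion whose coefficients are read along the subordinator.

\subsection{The equation and standing assumptions}
Let $\sigma=\{\sigma(y),\ y\ge0\}$ be a subordinator, not identically zero, with
\[
\E[e^{-\lambda\sigma(y)}]=e^{-yf(\lambda)},\qquad f(\lambda)=b\lambda+\int_0^\infty(1-e^{-\lambda s})\nu(ds).
\]
Here $b\ge0$ and $\int(s\wedge1)\nu(ds)<\infty$, and nothing else is assumed. We denote by $L(t)=\inf\{y\ge0:\sigma(y)>t\}$ the inverse of $\sigma$, and by
\[
U^\lambda(ds)=\int_0^\infty e^{-\lambda y}\,\bP(\sigma(y)\in ds)\,dy,\qquad U=U^0,
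\]
its potential measures. They are locally finite and have the same null sets. For $w$ smooth and bounded, put
\[
\partial_t^fw(t)=bw'(t)+\int_0^\infty(w(t)-w(t-s))\nu(ds),
\]
so that $-\partial_t^f$ is the generator of the process $t-\sigma(y)$. If $b=0$ and $w(t)=w_0$ for $t\le0$, this is the usual expression
\[
\partial_t^fw(t)=\frac{d}{dt}\int_0^t\overline\nu(t-s)(w(s)-w_0)\,ds,\qquad\overline\nu(s)=\nu(s,\infty).
\]
On a bounded time interval, every non-negative, non-increasing, integrable kernel is a.e.\ of the form $\overline\nu$.

Fix $d\ge1$ and $\delta\in(0,1]$, and put $p=d+1$. Let $a(t,x)$ be a Borel matrix on $\R\times\R^d$ such that
\begin{equation}\label{eq:ell}
a\xi\cdot\xi\ge\delta|\xi|^2,\qquad|a\xi|\le\delta^{-1}|\xi|,\qquad\xi\in\R^d.
\end{equation}
We consider two cases:
\[
\text{(N)}\quad\cA u=a^{ij}\partial_{ij}u,\qquad\qquad\text{(D)}\quad\cA u=\partial_i(a^{ij}\partial_ju).
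\]
Throughout, $C$ and $c$ are positive constants \emph{depending only on $d$ and $\delta$}, and $B_r$ is the open ball of radius $r$ centred at the origin.

Let $\Omega\subset\R^d$ be bounded and open, let $Q=(0,t_*)\times\Omega$ with $t_*<\infty$, and let $g\in L^p(Q)$ be extended by zero. A bounded Borel function $u$ on $(-\infty,t_*)\times\Omega$ is a \emph{solution} of
\begin{equation}\label{eq:main}
\partial_t^fu-\cA u=g\quad\text{in }Q
\end{equation}
if $\nabla u,D^2u\in L^p_{\rm loc}(Q)$ in case (N), or $\nabla u\in L^2_{\rm loc}(Q)$ in case (D), and \eqref{eq:main} holds in the sense of distributions. The value of $\partial_t^fu$ on $\varphi\in C_c^\infty(Q)$ is
\[
\int_{-\infty}^{t_*}\int_\Omega u(t,x)\Big(-b\,\partial_t\varphi(t,x)+\int_0^\infty(\varphi(t,x)-\varphi(t+s,x))\nu(ds)\Big)dx\,dt.
\]
\emph{Subsolutions} and \emph{supersolutions} are defined by replacing the equality in \eqref{eq:main} with $\le$ and $\ge$. We write $\|u\|$ for the supremum of $|u|$ on $(-\infty,t_*)\times\Omega$. The source is measured by
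\begin{equation}\label{eq:Ng}
N_g(t)=\Big(\int_{[0,t)}\|g(t-s,\cdot)\|_{L^p(\Omega)}^p\,U(ds)\Big)^{1/p}.
\end{equation}
The function $N_g^p$ is integrable on $(0,t_*)$, and it is bounded if $g$ is.

\begin{rmk}\label{rmk:scal}
If $u$ solves \eqref{eq:main}, then $u(t,x_0+Rx)$ solves an equation of the same type with $R^2f$ in place of $f$. Since our constants do not depend on $f$, it is enough to state interior estimates for $\Omega=B_1$.
\end{rmk}

The following simple lemma is all we need to know about the small values of $L$.

\begin{lem}\label{lem:clock}
Let $\tau>0$ and $\kappa=1\vee f(1/\tau)$. Then $\bP(\sigma(y)>\tau)\le2\kappa y$ for every $y>0$, and $\E[(1\wedge L(\tau))^{-1/2}]\le3\sqrt\kappa$.
\end{lem}
\begin{proof}
We have $(1-e^{-1})\bP(\sigma(y)>\tau)\le\E[1-e^{-\sigma(y)/\tau}]\le yf(1/\tau)$, which gives the first claim. Since $L(\tau)<y$ implies $\sigma(y)>\tau$, and $\kappa\ge1$, it follows that $\bP(1\wedge L(\tau)<y)\le2\kappa y$ for all $y>0$. Hence the expectation is at most $\int_0^\infty(1\wedge2\kappa r^{-2})\,dr=2\sqrt{2\kappa}$.
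\end{proof}

\subsection{Diffusions with a frozen clock}
Let $\tilde a(y,x)$ be a Borel matrix on $[0,\infty)\times\R^d$ which satisfies \eqref{eq:ell} and is smooth in $x$, with bounded $x$-derivatives of each order. Let $\tilde\cA_y$ be the corresponding operator, of type (N) or (D), and let $M$ be the diffusion with generator $\tilde\cA_y$ and $M(0)=x$. We denote by $T_O$ its exit time from an open set $O$, and we reserve $T$ for the exit time from $B_{3/4}$. The next lemma is a probabilistic form of the classical theory, and its proof is in Appendix \ref{app}. The point is that no constant depends on the smoothness of $\tilde a$.

\begin{lem}\label{lem:frozen}
There are $\beta\in(0,1/2]$ and $m\ge1$, depending only on $d$ and $\delta$, such that the following statements hold for $\ell\in(0,1]$ and bounded Borel functions $\phi,h$.
\begin{itemize}
\item[(a)] In both cases, for $x\in B_{3/4}$ we have $\E^x|M(T\wedge\ell)-x|^2\le C\ell$ and
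\[
\E^x\int_0^{T\wedge\ell}|h(y,M(y))|\,dy\le C\ell^{d/(2p)}\|h\|_{L^p((0,\ell)\times B_{3/4})}.
\]
\item[(b)] In both cases, the function
\[
v(x)=\E^x\Big[\phi(T\wedge\ell,M(T\wedge\ell))+\int_0^{T\wedge\ell}h(y,M(y))\,dy\Big]
\]
satisfies, for $x,x'\in B_{1/2}$,
\[
|v(x)-v(x')|\le C\ell^{-\beta/2}|x-x'|^\beta\big(\sup|\phi|+\|h\|_{L^p((0,\ell)\times B_{3/4})}\big).
\]
\item[(c)] In case (N), for $x\in O\subset B_R$,
\[
\E^x\int_0^{T_O}|h(y,M(y))|\,dy\le CR^{d/p}\|h\|_{L^p((0,\infty)\times O)}.
\]
\item[(d)] In case (N), for $x\in B_{1/2}$ and a Borel set $\Gamma\subset(1/2,1)\times B_{1/2}$,
\[
\bP^x\Big(\int_0^T1_\Gamma(y,M(y))\,dy>0\Big)\ge c|\Gamma|^m.
\]
\item[(e)] In case (D), if $\phi=0$ and $h=\dv_xF$ with $F$ bounded, then the function $v$ in (b) satisfies $\|v\|_{L^2(B_{3/4})}\le C\|F\|_{L^2((0,\ell)\times B_{3/4})}$.
\end{itemize}
\end{lem}

\subsection{Construction of the process}\label{sub:constr}
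Let $u$ be a subsolution. Fix $0<t_0<t_1<t_*$ and an open set $O$ with $\overline O\subset\Omega$, and put $K=[t_0,t_1]\times\overline O$. Let $\rho_\ep(t,x)=\ep^{-1-d}\rho(t/\ep,x/\ep)$, where $\rho$ is a smooth probability density with compact support in $(0,1)\times B_1$, and write $h_\ep=h*\rho_\ep$. Thus $h_\ep(t,\cdot)$ only involves the past of $t$. In what follows $\ep$ is small.

The function $u_\ep$ is smooth on $(-\infty,t_1]\times\overline O$, has bounded derivatives there, and $|u_\ep|\le\|u\|$. The matrix $a_\ep$ is smooth, has bounded derivatives and satisfies \eqref{eq:ell}. Let $\cA_\ep$ be the operator with coefficients $a_\ep$. Testing the inequality for $u$ against translates of the reflected mollifier, we get
\begin{equation}\label{eq:moll}
\partial_t^fu_\ep-\cA_\ep u_\ep\le g_\ep+r_\ep\quad\text{on }K,
\end{equation}
where
\begin{align*}
r_\ep&=(a^{ij}\partial_{ij}u)_\ep-a_\ep^{ij}\partial_{ij}u_\ep&&\text{in case (N)},\\
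r_\ep&=\dv F_\ep,\quad F_\ep=(a\nabla u)_\ep-a_\ep\nabla u_\ep&&\text{in case (D)}.
\end{align*}
Since $a_\ep\to a$ boundedly and a.e., we have $r_\ep\to0$ in $L^p(K)$ in case (N), and $F_\ep\to0$ in $L^2(K)$ in case (D).

Let $W$ be a Brownian motion in $\R^d$ independent of $\sigma$. For $(t,x)\in[t_0,t_1]\times O$, define $Z(y)=(t-\sigma(y),M(y))$, where $M$ is the strong solution of
\begin{equation}\label{eq:sde}
dM(y)=\big(a_\ep+a_\ep^{\top}\big)^{1/2}(Z(y))\,dW(y)+\mathbf b_\ep(Z(y))\,dy,\qquad M(0)=x.
\end{equation}
Here $\mathbf b_\ep=0$ in case (N), and $\mathbf b_\ep^j=\partial_ia_\ep^{ij}$ in case (D). The coefficients are bounded and Lipschitz, so \eqref{eq:sde} is well posed. By independence, \emph{given the path of $\sigma$, the process $M$ is the diffusion of Lemma \ref{lem:frozen} with $\tilde a(y,\cdot)=a_\ep(t-\sigma(y),\cdot)$}. Moreover, given this path, $L(\tau)$ is a constant for every $\tau$.

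The process $Z$ has generator $\cA_\ep-\partial_t^f$, and $Z(y)\in K$ for $y<T_O\wedge L(t-t_0)$. Hence It\^o's formula and \eqref{eq:moll} give, for every bounded stopping time $S\le T_O\wedge L(t-t_0)$,
\begin{equation}\label{eq:dynkin}
u_\ep(t,x)\le\E\Big[u_\ep(Z(S))+\int_0^S(g_\ep+r_\ep)(Z(y))\,dy\Big].
\end{equation}
The inequality is reversed for supersolutions, and it is an equality for solutions.

To average over the clock, put
\[
I_q[h](t)=\int_{[0,t-t_0]}\|h(t-s,\cdot)\|_{L^q(O)}^q\,U(ds),\qquad t\in[t_0,t_1].
\]

\begin{lem}\label{lem:err}
For every Borel function $h$ on $K$ and every $q\ge1$,
\begin{equation}\label{eq:occ}
\E\int_0^{L(t-t_0)}\|h(t-\sigma(y),\cdot)\|_{L^q(O)}^q\,dy\le I_q[h](t).
\end{equation}
Moreover:
\begin{itemize}
\item[(i)] $I_p[r_\ep]\to0$ in case (N), and $I_2[F_\ep]\to0$ in case (D), in $L^1(t_0,t_1)$;
\item[(ii)] $I_p[g_\ep]\le\esssup N_g^p$, and $\limsup_{\ep\to0}I_p[g_\ep](t)\le N_g(t)^p$ for a.e.\ $t$.
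\end{itemize}
\end{lem}
\begin{proof}
For $y<L(t-t_0)$ we have $\sigma(y)\le t-t_0$, so \eqref{eq:occ} follows from the definition of $U$. Fubini's theorem gives $\int_{t_0}^{t_1}I_q[h]\,dt\le U([0,t_*])\|h\|_{L^q(K)}^q$, which proves (i). By Jensen's inequality $I_p[g_\ep]\le\overline\rho_\ep*N_g^p$, where $\overline\rho_\ep$ is the time marginal of $\rho_\ep$. The right-hand side tends to $N_g^p$ at its Lebesgue points, which proves (ii).
\end{proof}

From now on $\ep\to0$ along a sequence for which the convergence in (i) also holds for a.e.\ $t$. For solutions, the outcome of the construction is the following formula.

\begin{prop}\label{prop:rep}
Let $u$ be a solution with $\Omega=B_1$, in case (N) or (D). Let $\tau>0$, $y_0\in(0,1]$, and let $J\subset(\tau,t_*)$ be a compact interval. Take $O=B_{3/4}$, $t_0=\min J-\tau$, $t_1=\max J$ and $\ell=y_0\wedge L(\tau)$. Then, on $J\times B_{3/4}$, we have $u_\ep=V_\ep+R_\ep$, where
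\[
V_\ep(t,x)=\E\Big[u_\ep(Z(T\wedge\ell))+\int_0^{T\wedge\ell}g_\ep(Z(y))\,dy\Big]
\]
and $\|R_\ep(t,\cdot)\|_{L^2(B_{3/4})}\to0$, both for a.e.\ $t\in J$ and in $L^1(J)$.
\end{prop}
\begin{proof}
For $t\in J$ we have $0<\ell\le L(t-t_0)$ a.s. By \eqref{eq:dynkin}, $R_\ep(t,x)=\E\int_0^{T\wedge\ell}r_\ep(Z(y))\,dy$. Condition on $\sigma$. In case (N), Lemma \ref{lem:frozen}(a), Jensen's inequality and \eqref{eq:occ} give $|R_\ep(t,x)|\le CI_p[r_\ep](t)^{1/p}$. In case (D), Lemma \ref{lem:frozen}(e), the inequalities of Minkowski and Jensen, and \eqref{eq:occ} give $\|R_\ep(t,\cdot)\|_{L^2(B_{3/4})}\le CI_2[F_\ep](t)^{1/2}$. We conclude by Lemma \ref{lem:err}(i).
\end{proof}

\section{The estimates}\label{sec:est}

\subsection{The maximum principle}
The first result is the analogue of the estimate of Aleksandrov, Bakelman, Pucci and Krylov. Its hypothesis says that $u\le0$ in the past and on the parabolic boundary of $Q$.

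\begin{thm}\label{thm:abp}
Let $u$ be a subsolution in case (N), with $\Omega\subset B_R$. Suppose that for every $\eta>0$ there are $t_0\in(0,t_*)$ and a compact set $H\subset\Omega$ such that $u\le\eta$ a.e.\ outside $(t_0,t_*)\times H$. Then, for a.e.\ $t\in(0,t_*)$,
\[
\esssup_\Omega u(t,\cdot)\le CR^{d/(d+1)}N_{g^+}(t).
\]
\end{thm}
\begin{proof}
We may replace $g$ by $g^+$. Fix $\eta$, the corresponding $t_0$ and $H$, a time $t_1\in(t_0,t_*)$, and an open set $O\supset H$ with $\overline O\subset\Omega$. For small $\ep$ we have $u_\ep\le\eta$ on $(-\infty,t_0]\times\overline O$ and on $(-\infty,t_1]\times\partial O$.

Let $(t,x)\in[t_0,t_1]\times O$ and $S=T_O\wedge L(t-t_0)$, which is a.s.\ finite. By right-continuity $\sigma(L(t-t_0))\ge t-t_0$, so that $u_\ep(Z(S))\le\eta$. Apply \eqref{eq:dynkin} to $S\wedge n$ and let $n\to\infty$ to get
\[
u_\ep(t,x)\le\eta+\E\int_0^S(g_\ep+|r_\ep|)(Z(y))\,dy.
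\]
Condition on $\sigma$ and use Lemma \ref{lem:frozen}(c) with
\[
h(y,\cdot)=1_{\{y<L(t-t_0)\}}(g_\ep+|r_\ep|)(t-\sigma(y),\cdot).
\]
Jensen's inequality and \eqref{eq:occ} then give
\[
u_\ep(t,x)\le\eta+CR^{d/p}\big(I_p[g_\ep](t)^{1/p}+I_p[r_\ep](t)^{1/p}\big).
\]
By Lemma \ref{lem:err}, $u\le\eta+CR^{d/p}N_g$ a.e.\ in $(t_0,t_1)\times O$. Since $t_1$ is arbitrary, and $u\le\eta$ a.e.\ outside $(t_0,t_*)\times O$, the same bound holds a.e.\ in $Q$. Let $\eta\to0$.
\end{proof}

\subsection{The weak Harnack inequality}
The earlier cylinder of the classical inequality is now described by the law of the time elapsed on the clock, namely by the measure
\[
\mu(ds)=\int_{1/2}^1\bP(\sigma(y)\in ds)\,dy.
\]

\begin{thm}\label{thm:harnack}
There is $\gamma>0$, depending only on $d$ and $\delta$, with the following property. Let $u$ be a supersolution in case (N), with $\Omega=B_1$, and let $u\ge0$ on $(-\infty,t_*)\times B_1$. Then, for a.e.\ $t\in(0,t_*)$,
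\[
\Big(\int_{[0,t)}\int_{B_{1/2}}u(t-s,z)^\gamma\,dz\,\mu(ds)\Big)^{1/\gamma}\le C\Big(\essinf_{B_{1/2}}u(t,\cdot)+N_g(t)\Big).
\]
\end{thm}
\begin{proof}
Take $\tau,J,O,t_0,t_1$ as in Proposition \ref{prop:rep}, and $\ell=1\wedge L(\tau)$. Fix $t\in J$, $x\in B_{1/2}$ and $\theta>0$. Let $S'$ be the first entrance time of $Z$ in the closed set
\[
\{(s,z)\in(-\infty,t]\times\overline B_{1/2}:\ u_\ep(s,z)\ge\theta\},
\]
and let $S=S'\wedge T\wedge\ell$. By right-continuity, $u_\ep(Z(S))\ge\theta$ on $\{S'<T\wedge\ell\}$. We use the reversed form of \eqref{eq:dynkin}, and we estimate the integral by Lemma \ref{lem:frozen}(a) and \eqref{eq:occ}. As $u_\ep\ge0$, this gives
\[
\theta\,\bP(S'<T\wedge\ell)\le A_\ep:=u_\ep(t,x)+CI_p[g_\ep](t)^{1/p}+CI_p[r_\ep](t)^{1/p}.
\]
The random set
\[
\Gamma=\{(y,z):\ 1/2<y<\ell,\ z\in B_{1/2},\ u_\ep(t-\sigma(y),z)\ge\theta\}
\]
depends only on $\sigma$. If $(y,M(y))\in\Gamma$ for some $y<T$, then $S'<T\wedge\ell$. Hence Lemma \ref{lem:frozen}(d) and Jensen's inequality yield
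\[
\bP(S'<T\wedge\ell)\ge c\,\E[|\Gamma|^m]\ge c\,(\E|\Gamma|)^m.
\]
Now $\sigma(y)<\tau$ implies $y<L(\tau)$. Therefore $\E|\Gamma|\ge\pi(\theta)$, where $\pi(\theta)$ is the $\mu(ds)\,dz$ measure of the set
\[
\{(s,z)\in[0,\tau)\times B_{1/2}:\ u_\ep(t-s,z)\ge\theta\}.
\]
We have shown that $\pi(\theta)\le C\min\{1,(A_\ep/\theta)^{1/m}\}$ for all $\theta>0$. Integrating against $\gamma\theta^{\gamma-1}d\theta$, with $\gamma=1/(2m)$, we find
\[
\int_{[0,\tau)}\int_{B_{1/2}}u_\ep(t-s,z)^\gamma\,dz\,\mu(ds)\le CA_\ep^\gamma.
\]
Since $u_\ep\to u$ a.e., Fubini's theorem shows that, for a.e.\ $t$, the integrand converges $\mu(ds)\,dz$-a.e.\ and $u_\ep(t,x)\to u(t,x)$ for a.e.\ $x$. By Fatou's lemma and Lemma \ref{lem:err} we obtain the claim for a.e.\ $t\in(\tau,t_*)$, with $[0,\tau)$ in place of $[0,t)$. Finally let $\tau\uparrow t$ through the rationals.
\end{proof}

\subsection{Smoothness in space}
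From here on we treat both forms of the equation, and $\beta$ is the classical exponent of Lemma \ref{lem:frozen}.

\begin{thm}\label{thm:space}
Let $u$ be a solution in case (N) or (D), with $\Omega=B_1$. Let $\tau\in(0,t_*)$ and $\kappa=1\vee f(1/\tau)$. Then, for a.e.\ $t\in(\tau,t_*)$, the function $u(t,\cdot)$ has a continuous version on $B_{1/2}$, which satisfies
\[
|u(t,x)-u(t,x')|\le C\big(\sqrt\kappa\,|x-x'|\big)^\beta\big(\|u\|+N_g(t)\big).
\]
\end{thm}
\begin{proof}
We use Proposition \ref{prop:rep} with $y_0=1$. Fix $t\in J$. Given $\sigma$, the number $\ell=1\wedge L(\tau)$ and the coefficients of $M$ are fixed, and they do not depend on the starting point $x$. We can therefore apply Lemma \ref{lem:frozen}(b) with
\[
\phi(y,\cdot)=u_\ep(t-\sigma(y),\cdot),\qquad h(y,\cdot)=1_{\{y<\ell\}}\,g_\ep(t-\sigma(y),\cdot).
\]
For $x,x'\in B_{1/2}$ it gives
\[
|V_\ep(t,x)-V_\ep(t,x')|\le C|x-x'|^\beta\,\E\Big[\ell^{-\beta/2}\big(\|u\|+\|h\|_{L^p((0,\ell)\times B_{3/4})}\big)\Big].
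\]
Let $p'\le2$ be the exponent conjugate to $p$. Since $\beta p'\le1$, Jensen's inequality and Lemma \ref{lem:clock} give $\E[\ell^{-\beta p'/2}]^{1/p'}\le(3\sqrt\kappa)^\beta$. By H\"older's inequality and \eqref{eq:occ},
\[
|V_\ep(t,x)-V_\ep(t,x')|\le C\big(\sqrt\kappa\,|x-x'|\big)^\beta\big(\|u\|+I_p[g_\ep](t)^{1/p}\big).
\]
For a.e.\ $t\in J$ we have $V_\ep(t,\cdot)=u_\ep(t,\cdot)-R_\ep(t,\cdot)\to u(t,\cdot)$ in $L^2(B_{1/2})$. The H\"older seminorm is lower semicontinuous under this convergence, so Lemma \ref{lem:err}(ii) concludes the proof.
\end{proof}

\subsection{Smoothness in time}
Regularity in time does depend on the subordinator. Let $U^\lambda_h$ be the translate of $U^\lambda$ by $h$, let $\|\cdot\|_{TV}$ be the total variation norm, and put
\[
\omega(h)=\sup_{0\le h'\le h}\|U^1-U^1_{h'}\|_{TV}.
\]

\begin{lem}\label{lem:omega}
\begin{itemize}
\item[(i)] For $\lambda\ge1$ we have $\|U^\lambda-U^\lambda_h\|_{TV}\le2\omega(h)$.
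\item[(ii)] If $U$ is absolutely continuous, then $\omega(h)\to0$ as $h\to0$.
\item[(iii)] If $U$ has a non-increasing density on $(0,\infty)$ and no atom at $0$, then $\omega(h)\le4U([0,h])\le4e/f(1/h)$.
\end{itemize}
\end{lem}
\begin{proof}
The Laplace transform of $U^\lambda$ is $1/(\lambda+f)$. Hence
\[
U^\lambda=U^1-(\lambda-1)U^1*U^\lambda,\qquad U^1=U-U*U^1.
\]
As $U^\lambda$ has mass $1/\lambda$, the first identity gives (i). Statement (ii) is the continuity of translations in $L^1$. In (iii), monotonicity gives $\|U-U_h\|_{TV}\le2U([0,h])$, and the second identity doubles this bound. Finally, $U([0,h])\le e\int e^{-s/h}U(ds)=e/f(1/h)$.
\end{proof}

The next step shows that a solution is close to its average along the clock alone.

\begin{prop}\label{prop:mean}
Let $u,\tau,\kappa$ be as in Theorem \ref{thm:space}, and suppose that $A:=\|u\|+\esssup N_g$ is finite. Then, for every $y_0>0$ and a.e.\ $(t,x)\in(2\tau,t_*)\times B_{1/4}$,
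\begin{equation}\label{eq:mean}
\big|u(t,x)-\E[u(t-\sigma(y_0),x)]\big|\le CA(\kappa y_0)^{\beta/2}.
\end{equation}
\end{prop}
\begin{proof}
We may assume $\kappa y_0\le1$, since otherwise the claim is trivial. Use Proposition \ref{prop:rep} with $J\subset(2\tau,t_*)$, and let $t\in J$, $x\in B_{1/4}$. For small $\ep$ and $s\in[t-\tau,t]$, the function $u_\ep(s,\cdot)$ is an average of small translates of functions $u(s',\cdot)$ with $s'>\tau$. By Theorem \ref{thm:space}, its $\beta$-H\"older seminorm on $B_{3/8}$ is at most $CA\kappa^{\beta/2}$.

Consider the event
\[
G=\{\sigma(y_0)\le\tau\}\cap\{|M(T\wedge\ell)-x|<1/8\}.
\]
By Lemma \ref{lem:clock} and Lemma \ref{lem:frozen}(a), its complement has probability at most $C\kappa y_0$. On $G$ we have $\ell=y_0<T$ and $M(y_0)\in B_{3/8}$, so that
\[
|u_\ep(Z(T\wedge\ell))-u_\ep(t-\sigma(y_0),x)|\le CA\kappa^{\beta/2}|M(T\wedge\ell)-x|^\beta.
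\]
We take expectations and use Lemma \ref{lem:frozen}(a) again, both for this term and for the integral of $g_\ep$. Together with Lemma \ref{lem:err}, this gives
\[
\big|V_\ep(t,x)-\E[u_\ep(t-\sigma(y_0),x)]\big|\le CA\big((\kappa y_0)^{\beta/2}+\kappa y_0+y_0^{d/(2p)}\big).
\]
The right-hand side is at most $CA(\kappa y_0)^{\beta/2}$, because $\beta\le1/2\le d/p$. As $\ep\to0$, the left-hand side converges in $L^1(J\times B_{1/4})$ to that of \eqref{eq:mean}.
\end{proof}

We can now state the full interior estimate.

\begin{thm}\label{thm:time}
Under the assumptions of Proposition \ref{prop:mean}, for all $t,t'\in(2\tau,t_*)$ outside a null set and all $x,x'\in B_{1/4}$, the versions given by Theorem \ref{thm:space} satisfy
\[
|u(t,x)-u(t',x')|\le CA\Big[\big(\sqrt\kappa\,|x-x'|\big)^\beta+\big(\kappa\,\omega(|t-t'|)\big)^{\beta/(2+\beta)}\Big].
\]
\end{thm}
\begin{proof}
For $\lambda\ge1$ put $u^\lambda(t,x)=\lambda\int u(t-s,x)U^\lambda(ds)$. Integrating \eqref{eq:mean} against $\lambda e^{-\lambda y_0}dy_0$, we get $|u-u^\lambda|\le CA(\kappa/\lambda)^{\beta/2}$ a.e.\ in $(2\tau,t_*)\times B_{1/4}$. On the other hand, Lemma \ref{lem:omega}(i) gives
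\[
|u^\lambda(t,x)-u^\lambda(t',x)|\le2\lambda\|u\|\,\omega(|t-t'|).
\]
Take $\lambda=2^n\kappa$ with $n=0,1,2,\dots$, and write $\zeta=\kappa\,\omega(|t-t'|)$. For $t\ne t'$ outside a fixed null set, we obtain
\[
|u(t,x)-u(t',x)|\le CA\big(2^{-n\beta/2}+2^n\zeta\big)
\]
for all $n$ and a.e.\ $x\in B_{1/4}$, hence for all such $x$ by continuity. If $\zeta\le1$, choose $n$ with $2^n\le\zeta^{-2/(2+\beta)}<2^{n+1}$; the bound becomes $CA\zeta^{\beta/(2+\beta)}$. If $\zeta>1$, this last bound is trivial. Theorem \ref{thm:space} accounts for the change from $x$ to $x'$.
\end{proof}

The next proposition shows that the modulus $\omega$ cannot be avoided, even without a source and with coefficients depending only on $t$. For such coefficients, cases (N) and (D) coincide.

\begin{prop}\label{prop:sharp}
Let $d\ge2$, $\delta\le1/2$, $\Omega=B_1$ and $g=0$.
\begin{itemize}
\item[(i)] If $0<t<t+h<t_*$, there are a matrix $a$ independent of $x$ and a continuous solution $u$ such that $\|u\|\le3$ and $|u(t+h,0)-u(t,0)|\ge\frac12\|U^1-U^1_h\|_{TV}$.
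\item[(ii)] If $U$ is not absolutely continuous, there are a matrix $a$ independent of $x$ and a solution $u$ with no continuous version on $Q$.
\end{itemize}
\end{prop}
\begin{proof}
For a Borel function $\phi$ on $\R$ with $|\phi|\le1$, put $w=U^1*\phi$. Then $|w|\le1$ and $\partial_t^fw=\phi-w$ in the sense of distributions. Indeed, for smooth $\phi$ this is the resolvent identity of the process $t-\sigma(y)$, and the general case follows by mollification. Therefore
\[
u(t,x)=w(t)+2(x_1^2-x_2^2),\qquad a(t)=\operatorname{diag}\Big(1+\frac{\phi(t)-w(t)}4,1,\dots,1\Big)
\]
satisfy \eqref{eq:ell} and $\partial_t^fu=\cA u$. Since
\[
w(t+h)-w(t)=\int\phi(t+h-s)\,(U^1-U^1_h)(ds),
\]
a suitable continuous $\phi$ gives (i).

For (ii), choose a compact Lebesgue null set $H$ with $\eta:=U^1(H)>0$. Let $D$ be an open set containing $q-H$ for every rational $q$, with $|D|<\eta t_*$, and take $\phi=1_D$. By compactness, $t-H\subset D$ for all $t$ in a neighbourhood of each rational. Thus $w\ge\eta$ on a dense open set. A continuous version of $w$ on $(0,t_*)$ would then be at least $\eta$ everywhere, while $\int_\R w=|D|<\eta t_*$. So $w$ has no such version, and neither has $u$.
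\end{proof}

\begin{cor}\label{cor:iff}
Let $\delta\le1/2$ and $\Omega=B_1$, and consider either case (N) or case (D). The following are equivalent:
\begin{enumerate}
\item the potential measure $U$ is absolutely continuous;
\item for all coefficients satisfying \eqref{eq:ell} and all bounded $g$, every solution of \eqref{eq:main} has a continuous version on $Q$.
\end{enumerate}
If $d\ge2$, one may restrict (2) to $g=0$.
\end{cor}
\begin{proof}
If (1) holds, then Theorem \ref{thm:time}, Lemma \ref{lem:omega}(ii) and Remark \ref{rmk:scal} give (2). If (1) fails, use Proposition \ref{prop:sharp}(ii). For $d=1$, take instead $u=w$ and $g=\phi-w$ in its proof.
\end{proof}

\section{Some models with memory}\label{sec:models}

\subsection{Examples of kernels}
Condition (1) of Corollary \ref{cor:iff} holds whenever $b=0$ and $\overline\nu*l=1$ for some non-negative $l\in L^1_{\rm loc}[0,\infty)$, because then $U(ds)=l(s)\,ds$. So the existence of such an $l$, which is the basic assumption on the kernel in \cite{KRZ2}, is by itself enough for continuity. Let us make the estimates explicit in some cases.

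\begin{exmp}
Let $f(\lambda)=\lambda^\alpha$ with $\alpha\in(0,1]$. Then $U(ds)=s^{\alpha-1}ds/\Gamma(\alpha)$, and Theorem \ref{thm:abp} reads
\[
u(t,x)\le CR^{\frac d{d+1}}\Big(\frac1{\Gamma(\alpha)}\int_0^t\int_\Omega(t-s)^{\alpha-1}g^+(s,z)^{d+1}\,dz\,ds\Big)^{\frac1{d+1}}.
\]
For $\alpha=1$ this is Krylov's estimate. The function $N_g$ is bounded as soon as $g\in L^q(0,t_*;L^{d+1}(\Omega))$ with $q>(d+1)/\alpha$. By Lemma \ref{lem:omega}(iii), $\omega(h)\le5h^\alpha$. Hence Theorem \ref{thm:time} gives the H\"older exponents $\beta$ in space and $\alpha\beta/(2+\beta)$ in time, with a constant $C$ independent of $\alpha$. For $\alpha<1$, the measure $\mu$ has a continuous positive density on $(0,\infty)$. Thus Theorem \ref{thm:harnack} controls the $L^\gamma$ norm of $u$ on every cylinder $(t',t'')\times B_{1/2}$ with $0<t'<t''<t$.
\end{exmp}

\begin{exmp}
If $f$ is an unbounded complete Bernstein function, then $U$ has a completely monotone density (see \cite{SSV}), so that $\omega(h)\le4e/f(1/h)$. This covers the distributed order derivatives, $f(\lambda)=\int_{(0,1]}\lambda^\alpha\varpi(d\alpha)$ with $\varpi$ finite and non-zero, for which solutions are H\"older continuous. It also covers kernels of order zero. For the gamma subordinator, $f(\lambda)=\log(1+\lambda)$, solutions are $\beta$-H\"older in space, and their modulus of continuity in time is $O(|\log h|^{-\beta/(2+\beta)})$.
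\end{exmp}

\begin{exmp}
Let $b=0$, and let $\nu$ consist of unit masses at the points $2^{-n^2}$, $n\ge1$. Then $\sigma$ is strictly increasing, and $\sigma(y)=\sum_n2^{-n^2}P_n(y)$ with independent Poisson processes $P_n$. By the Borel--Cantelli lemma, a.s.\ $P_n(y)\le n$ for all large $n$. So $\sigma(y)$ belongs a.s.\ to a rational translate of
\[
H=\Big\{\sum_nk_n2^{-n^2}:\ k_n\in\{0,\dots,n\}\Big\}.
\]
For each $n$, the set $H$ is covered by $(n+1)!$ intervals of length $2^{-n^2}$. Hence it is null, and $U$ is singular. For this kernel all solutions with bounded source are H\"older continuous in space, while some are discontinuous in time.
\end{exmp}

\subsection{Nonlinear equations and a Liouville property}
Let $F(X,t,x)$ be a Borel function of a symmetric matrix $X$ and of $(t,x)$, with $F(0,t,x)=0$ and
\[
\delta\tr Y\le F(X+Y,t,x)-F(X,t,x)\le\delta^{-1}\tr Y\qquad\text{for all }Y\ge0.
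\]
This includes the operators of Bellman and Isaacs type.

\begin{cor}
Let $\Omega=B_1$, and let $u$ be bounded, with $\nabla u,D^2u\in L^p_{\rm loc}(Q)$ and
\[
\partial_t^fu=F(D^2u,t,x)+g\quad\text{in }Q.
\]
Then Theorems \ref{thm:space} and \ref{thm:time} apply to $u$. Suppose moreover that $g=0$, that $F$ does not depend on $x$, and that $\nabla u$ is bounded on $(-\infty,t_*)\times B_1$. Then $\nabla u(t,\cdot)$ is locally $\beta$-H\"older continuous for a.e.\ $t\in(0,t_*)$.
\end{cor}
\begin{proof}
The difference $F(X,t,x)-F(X',t,x)$ lies between the minimum and the maximum of $\tr(a(X-X'))$ over the symmetric matrices $a$ with eigenvalues in $[\delta,\delta^{-1}]$. Taking a convex combination of a minimizer and a maximizer, we can write it as $\tr(a(X-X'))$, with $a$ a Borel function of $(X,X',t,x)$. With $X'=0$, this shows that $u$ solves \eqref{eq:main} in case (N). Under the further assumptions, the spatial difference quotients of $u$ are uniformly bounded and solve homogeneous equations of type (N) in smaller balls. Apply Theorem \ref{thm:space} to them, using Remark \ref{rmk:scal}, and pass to the limit.
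\end{proof}

\begin{cor}
In both cases (N) and (D), a bounded solution of $\partial_t^fu=\cA u$ on the whole of $\R\times\R^d$ does not depend on $x$.
\end{cor}
\begin{proof}
Fix $R$, and choose $\tau$ so large that $R^2f(1/\tau)\le1$. Theorem \ref{thm:space}, applied to time translates of $u(t,Rx)$, gives $|u(t,x)-u(t,x')|\le C\|u\|(|x-x'|/R)^\beta$ on $B_{R/2}$ for a.e.\ $t$. Let $R\to\infty$.
\end{proof}

\appendix
\section{Proofs from Section \ref{sec:exit}}\label{app}

\subsection{The classical results}
Let $\tilde\cA_y$ and $M$ be as in Lemma \ref{lem:frozen}, and fix $q>d+2$. We use the following known results, written for backward equations.

\begin{itemize}
\item[(K1)] \emph{Krylov's estimates} \cite[Chapter 2]{Kry}. In case (N), for $x\in B_1$,
\[
\E^x\int_0^1|h(y,M(y))|\,dy+\E^x\int_0^{T_{B_1}}|h(y,M(y))|\,dy\le C\|h\|_{L^p((0,\infty)\times\R^d)}.
\]
\item[(K2)] \emph{Aronson's estimate} \cite{Ar}. In case (D), the transition density of $M$ over a time interval of length $y$ is at most $Cy^{-d/2}e^{-c|x-x'|^2/y}$.
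\item[(K3)] \emph{Solvability} \cite{DK1}. Let $k$ and $h$ be bounded Borel functions, let $\phi$ be smooth and let $\ell>0$. The problem
\[
\partial_yv+\tilde\cA_yv-kv=-h\quad\text{in }(0,\ell)\times B_{3/4},
\]
with $v=\phi$ on the lateral boundary and at $y=\ell$, has a unique solution in $W^{1,2}_q$. This applies to both cases, since $\tilde a$ is smooth in $x$. The solution is continuous, and by It\^o's formula for Sobolev functions \cite[Section 2.10]{Kry} it is given by the Feynman--Kac formula.
\item[(K4)] \emph{The H\"older estimate} (\cite{KS} in case (N), De Giorgi and Nash in case (D); see \cite[Chapters VI and VII]{Lie} and \cite[Chapter III]{LSU}). There is $\beta=\beta(d,\delta)\in(0,1/2]$ such that, if $v\in W_q^{1,2}$ solves $\partial_yv+\tilde\cA_yv=-h$ in $D=(0,r^2)\times(x+B_r)$, then for $|x'-x|<r$
\[
|v(0,x)-v(0,x')|\le C\big(|x-x'|/r\big)^\beta\big(\sup_D|v|+r^{d/p}\|h\|_{L^p(D)}\big).
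\]
\item[(K5)] \emph{The weak Harnack inequality} \cite[Chapter VII]{Lie}. In case (N) there is $\gamma_0=\gamma_0(d,\delta)\in(0,1]$ such that, if $v\in W_q^{1,2}$ is non-negative and $\partial_yv+\tilde\cA_yv\le0$ in $(0,2)\times B_{3/4}$, then
\[
\Big(\int_{1/2}^1\int_{B_{1/2}}v^{\gamma_0}\,dx\,dy\Big)^{1/\gamma_0}\le C\inf_{B_{1/2}}v(0,\cdot).
\]
\end{itemize}

\subsection{Proof of Lemma \ref{lem:frozen}}
In case (N), statement (c) and the second bound in (a) follow from (K1) by Brownian scaling. The first bound in (a) holds because $M$ is a martingale with bounded diffusion matrix.

In case (D), by (K2), the density of $M(y)$ raised to the power $p'=(d+1)/d$ has integral at most $Cy^{-1/2}$. H\"older's inequality on $(0,\ell)\times\R^d$ gives the second bound in (a). Moreover, (K2) and the strong Markov property give $\E^x|M(\ell)-x|^2\le C\ell$ and $\E^x|M(\ell)-M(T\wedge\ell)|^2\le C\ell$. These imply the first bound.

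For (b), suppose first that $\phi$ is smooth. Then $v(x)=v(0,x)$, where $v(y,x)$ is the solution in (K3) with $k=0$. By (a), applied from every starting time,
\[
\sup|v|\le\sup|\phi|+C\|h\|_{L^p((0,\ell)\times B_{3/4})}.
\]
If $|x-x'|<r:=\sqrt\ell/4$, the claim follows from (K4). Otherwise it follows from the bound on $\sup|v|$. In particular, taking $h=0$, the laws of $(T\wedge\ell,M(T\wedge\ell))$ under $\bP^x$ and $\bP^{x'}$ differ by at most $C\ell^{-\beta/2}|x-x'|^\beta$ in total variation. By linearity, (b) then extends to bounded Borel $\phi$.

For (d), let $v_n$ be the solution in (K3) with $\ell=2$, $\phi=0$ and $k=h=n1_\Gamma$, so that
\begin{equation}\label{eq:vn}
\partial_yv_n+\tilde\cA_yv_n=-n1_\Gamma(1-v_n).
\end{equation}
By the Feynman--Kac formula, $0\le v_n\le1$ and
\[
v_n(0,x)=\E^x\Big[1-\exp\Big(-n\int_0^T1_\Gamma(y,M(y))\,dy\Big)\Big].
\]
This is at most the probability in (d). Multiply \eqref{eq:vn} by a non-negative $\chi\in C_c^\infty(B_{3/4})$ equal to $1$ on $B_{1/2}$, integrate over $(0,2)\times B_{3/4}$, and move the space derivatives onto $\tilde a^{ij}\chi$. We find that $n\iint_\Gamma(1-v_n)$ is bounded by a number independent of $n$. Hence $\iint_\Gamma v_n\to|\Gamma|$. Since $v_n^{\gamma_0}\ge v_n$, (K5) gives $\liminf_nv_n(0,x)\ge c|\Gamma|^{1/\gamma_0}$. This is (d), with $m=1/\gamma_0$.

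For (e), let $v(y,x)$ be the solution in (K3) with $k=0$, $\phi=0$ and $h=\dv F$. Multiplying the equation by $v$ and integrating by parts, we obtain
\[
\frac12\|v(0,\cdot)\|_{L^2(B_{3/4})}^2+\delta\iint|\nabla v|^2\le\iint|F||\nabla v|\le\delta\iint|\nabla v|^2+\frac1{4\delta}\iint|F|^2,
\]
where the integrals are over $(0,\ell)\times B_{3/4}$. This completes the proof. \qed

\end{document}
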